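\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Liouville theorem and interior singularities for the quaternionic
Monge-Amp\`ere equation.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\pt{\partial^2}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\cs{{\cal S}}
\def\cb{{\cal B}}
\def\qed{ Q.E.D.\medskip}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\begin{document}
\maketitle
\begin{abstract}
We prove that an entire plurisubharmonic solution of quadratic growth of the
quaternionic Monge-Amp\`ere equation $\det\pt u=1$ is a quadratic polynomial.
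The proof applies to a large class of equations defined by hyperbolic
polynomials, and it characterizes the regular points of a solution. We also show
that Pogorelov's interior regularity theorem is false over the quaternions: for
$n\geq 3$ the solution with zero boundary values in a uniformly convex domain of
$\HH^n$ may be singular inside.
\end{abstract}
\setcounter{section}{-1}

\section{Introduction.}
The interior theory of the real Monge-Amp\`ere equation $\det D^2u=1$ rests on
two theorems. By the theorem of J\"orgens, Calabi and Pogorelov an entire convex
solution is a quadratic polynomial. By Pogorelov's theorem a solution with zero
boundary values in a bounded convex domain is smooth inside (see
\cite{pogorelov}). The first theorem can be deduced from the estimate behind the
second, and both have complex analogues. In this paper we show that over the
quaternions they part company. The first one is true under the natural growth
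condition, and the second one is false.

For a real valued function $u$ on a domain in $\HH^n$ we denote by $\pt u$ the
hyperhermitian matrix $(\frac{\partial^2u}{\partial\bar q_i\partial q_j})$, and
by $\det$ the Moore determinant. Quaternionic plurisubharmonic (psh) functions
were introduced by S. Alesker \cite{alesker1} and, independently, by G. Henkin.
In \cite{alesker1} the measure $\det\pt u$ was defined for continuous psh $u$, and
the minimum principle was proved for it. The Dirichlet problem for the equation
$\det\pt u=f$ in strictly pseudoconvex domains was solved in continuous functions
by Alesker \cite{alesker2} and in smooth functions by J. Zhu \cite{zhu}; see
\cite{ma-zhu}, \cite{ma-zhou-zhu} for recent extensions. On compact manifolds the
equation is the subject of the conjecture of Alesker and Verbitsky \cite{av}. It
was solved on flat hyperK\"ahler manifolds in \cite{alesker3} and on all
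hyperK\"ahler manifolds in \cite{dinew-sroka}, and continuous solutions on locally
flat HKT-manifolds were obtained in \cite{gtv}. The second order estimates behind
these smoothness results are global: they use either a smooth boundary or the
absence of boundary.

Entire solutions are studied in Section 2. Our first main result is the following
case of Theorem \ref{liouville}.

\medskip
{\bf Theorem.} {\itshape Let $u$ be a continuous psh function on $\HH^n$ such
that $\det\pt u=1$ and
$$a|q|^2-C\leq u(q)\leq C(1+|q|^2)$$
for some $a,C>0$. Then $u$ is a quadratic polynomial.}
\medskip

The lower bound cannot be omitted, as we show in the appendix. Already for
homogeneous functions on $\HH^2$ this theorem contains Obata's uniqueness theorem
\cite{obata} for the Yamabe equation on $S^4$. Corollary \ref{obata} extends the
latter to all quaternionic projective spaces.

The theorem is deduced from an interior estimate (Theorem \ref{estimate}). This
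estimate also tells exactly where a solution is smooth. In the quaternionic case
the answer is as follows.

\medskip
{\bf Corollary \ref{criterion}.} {\itshape Let $u$ be a continuous psh solution
of $\det\pt u=f$, where $f$ is smooth and positive. Then $u$ is smooth near a
point if and only if some strictly psh $C^2$-function touches $u$ from below at
this point.}
\medskip

{\bf Remarks.} (a) For the complex equation the Liouville theorem under quadratic
growth was obtained very recently; see Chen, Hu and Sheng \cite{chs}, Chu and Liu
\cite{chu-liu}, and Hu and Sheng \cite{hu-sheng}. The last paper needs only the
lower bound. For the real $k$-Hessian equation it is due to Wang and Bao
\cite{wang-bao}, after the convex case in \cite{bcgj}.

(b) Our proof uses only the linear algebra of Section 1. Hence it applies at once
to the real, complex and quaternionic $k$-Hessian equations and to the octonionic
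Monge-Amp\`ere equation. Moreover $a|q|^2$ may be replaced by any strictly
admissible quadratic form, not necessarily a convex one, and then the growth
conditions are necessary as well as sufficient. As far as we know the quaternionic
and octonionic cases, and the complex case with $1<k<n$, are new.

(c) The main device is to compare $u$ with its mean value $u_h$ taken against the
{\itshape singular} kernel $|y|^{2-d}$, where $d$ is the real dimension. For this
kernel $u_h-u\leq h^2\Delta u_h$ at every point. So the information on second
derivatives which the maximum principle provides at a single point can be used.
Comparison of a solution with its averages goes back to Bedford and Taylor
\cite{bedford-taylor}. We produce maximum points in the manner of Omori and Yau,
and we finish with Savin's theorem \cite{savin}, as Y. Wang did in
\cite{ywang}.
\medskip

Section 3 is devoted to the second classical theorem. Its complex analogue was
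proved by B\l ocki \cite{blocki}: in every bounded convex domain in $\CC^n$ the
solution with unit right hand side and zero boundary values is smooth inside. Our
second main result is that the quaternionic analogue fails.

\medskip
{\bf Theorem \ref{singular}.} {\itshape Let $n\geq2$, $0<\gamma<2-\frac2n$, and
$$\Omega=\{(x,y)\in\HH^{n-1}\times\HH:\ |x|^\gamma+|y|^2<1\}.$$
There is a unique $u\in C(\bar\Omega)$ which is psh in $\Omega$ and satisfies
$\det\pt u=1$, $u|_{\partial\Omega}=0$. For some $c_0>0$ and $r_0<1$ one has
$$u(x,y)\geq u(0,y)+c_0|x|^\gamma\quad\mbox{whenever }(x,y)\in\Omega,\ |y|>r_0.$$
In particular $u$ is not twice differentiable at any of the interior points
$(0,y)$, $r_0<|y|<1$.}
\medskip

For $n\geq3$ one may take $\gamma>1$. Then $\Omega$ is uniformly convex with
boundary of class $C^{1,\gamma-1}$, and $u$ is Lipschitz. It follows that there is
no a priori estimate of Pogorelov type, even for smooth solutions in smooth
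uniformly convex domains (Corollary \ref{noestimate}). The reason is that
$|x|^\gamma(\Re y)_+^{1+\gamma/2}$ is psh over $\HH$, while over $\RR$ and $\CC$
the corresponding function is not. Thus a singularity along a quaternionic line is
able to die out gradually. A related feature of the equation appears in
\cite{alesker3}, where a square root replaces the logarithm in Yau's second order
estimate.

Let us say what is not proved here. We do not know whether the upper bound in the
Liouville theorem can be dropped, as in \cite{hu-sheng}. For $n=2$ our domains are
not convex, and the case of convex domains in $\HH^2$ remains open. Our results
neither prove nor disprove the conjecture of \cite{av}.

\section{Linear algebra.}
In this section we single out the properties of the Moore determinant which are
needed in Section 2. We denote by $\cs$ the space of real symmetric
$d\times d$-matrices, $d\geq3$, and by $I$ the identity matrix.

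\subsection{Polynomials of Monge-Amp\`ere type.}
\begin{definition}
A homogeneous real polynomial $P$ of degree $k\geq1$ on $\cs$ is of {\itshape
Monge-Amp\`ere type} if

(a) for every $A\in\cs$ one has $P(A+tI)=\prod_{i=1}^k(\lam_i(A)+t)$ with real
$\lam_i(A)$;

(b) if $A\geq0$ then all $\lam_i(A)\geq0$;

(c) $\sum_i\lam_i(A)=\frac kd\tr A$.
\end{definition}
Condition (a) is hyperbolicity in the sense of G\aa rding \cite{garding}.
Polynomials with these properties were studied by Harvey and Lawson, see
\cite{hl1}. Put
$$\Gamma=\{A:\ \lam_i(A)\geq0\mbox{ for all }i\},\qquad
\Gamma^\circ=\{A:\ \lam_i(A)>0\mbox{ for all }i\}.$$
By (b) and (c) the set $\Gamma$ contains all non-negative definite matrices, and
$\tr\geq0$ on $\Gamma$.

\begin{example}\label{ex}
(1) Let $\RR^d=\HH^n$. For $A\in\cs$ define a hyperhermitian matrix $A_\HH$ by
$$\xi^*A_\HH\,\xi=\tfrac14\sum_{e\in\{1,i,j,k\}}A(\xi e,\xi e),\quad\xi\in\HH^n,$$
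and put $P(A)=\det A_\HH$. A hyperhermitian matrix can be brought to a real
diagonal form by $Sp(n)$, and this does not change its Moore determinant
(\cite{alesker1}, Subsection 1.1). Hence (a)--(c) hold, and the $\lam_i(A)$ are
the eigenvalues of $A_\HH$. One has $\pt u=4(D^2u)_\HH$, so that
$\det\pt u=4^nP(D^2u)$.

(2) The elementary symmetric functions of the eigenvalues of $A$, of its complex
hermitian part, or of $A_\HH$ are of Monge-Amp\`ere type after the normalization
$P(I)=1$. So is the determinant of the octonionic hermitian part of a form on
$\RR^{16}$.
\end{example}

\begin{theorem}[G\aa rding \cite{garding}; see also \cite{hl1}]\label{garding}
(i) $\Gamma$ is a closed convex cone with interior $\Gamma^\circ$, and the
function $g=P^{1/k}$ is concave on $\Gamma$.

(ii) Let $A\in\Gamma^\circ$ and $N\in\cs$. Then
$P(N+tA)=P(A)\prod_i(\mu_i+t)$ with real $\mu_i$, and $N\in\Gamma$ if and only if
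all $\mu_i\geq0$.
\end{theorem}
Since $g$ is homogeneous of degree one, it follows that
\begin{equation}\label{concave}
P(A+N)\geq P(A),\quad dg_A(N)\geq g(N),\quad dg_A(A)=g(A)
\end{equation}
for all $A\in\Gamma^\circ$ and $N\in\Gamma$.

\subsection{Two inequalities.}
It is essential that the constant in the next lemma stays bounded as
$\kappa\to0$.
\begin{lemma}\label{trace}
For any $a,K>0$ there exists $C_0=C_0(a,K)$ with the following property. Let
$0<\kappa\leq K$, $0<m\leq2$, and let $A\in\Gamma$ satisfy
$$P(A)\geq m,\qquad P(A+\kappa aI)\leq(1+\kappa)^{k+1}m.$$
Then $\tr A\leq C_0$.
\end{lemma}
{\bf Proof.} All $\lam_i=\lam_i(A)$ are positive, and
$P(A+\kappa aI)\geq m(1+\kappa a\sum\lam_i^{-1})$. Hence
$$\sum_i\lam_i^{-1}\leq\frac{(1+\kappa)^{k+1}-1}{\kappa a}\leq
\frac{(1+K)^{k+1}-1}{Ka}.$$
So the $\lam_i$ are bounded from below. Their product is at most $2(1+K)^{k+1}$.
Therefore they are bounded from above, and it remains to use (c). \qed

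\begin{lemma}\label{elliptic}
For any $T$ there exists $C$ such that if $A\in\Gamma$, $P(A)=1$, $\tr A\leq T$,
and $N\geq0$, then
$$C^{-1}\tr N\leq dg_A(N)\leq C\tr N.$$
\end{lemma}
{\bf Proof.} In the notation of Theorem \ref{garding} we have
$dg_A(N)=\frac1k\sum\mu_i$ with all $\mu_i\geq0$. If $\mu=\max\mu_i$ then
$\mu A-N\in\Gamma$, so $\tr N\leq\mu T$. This gives the first inequality. Next
$(\tr N)I-N\geq0$, and so by (\ref{concave})
$$dg_A(N)\leq\tr N\cdot dg_A(I)=\frac{\tr N}k\sum_i\lam_i(A)^{-1}.$$
The $\lam_i(A)$ are at most $kT/d$ and their product is 1. Hence the last sum is
bounded. \qed

\section{Entire solutions and interior estimates.}
Throughout this section $P$ is a fixed polynomial of Monge-Amp\`ere type, and
constants may depend on it. We denote by $B_R\subset\RR^d$ the open ball of radius
$R$ centered at the origin.

\subsection{Main notions.}
A $C^2$-function $\varphi$ is called {\itshape strictly admissible} if
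$D^2\varphi\in\Gamma^\circ$. Let $f$ be a positive continuous function.
\begin{definition}\label{solution}
A continuous function $u$ is a {\itshape solution} of $P(D^2u)=f$ if for every
$C^2$-function $\varphi$ and every point $x$

(a) if $u-\varphi$ has a local maximum at $x$, then $D^2\varphi(x)\in\Gamma$ and
$P(D^2\varphi(x))\geq f(x)$;

(b) if $u-\varphi$ has a local minimum at $x$ and $D^2\varphi(x)\in\Gamma$, then
$P(D^2\varphi(x))\leq f(x)$.
\end{definition}
This is the usual notion of viscosity solution. It is preserved when $u$ and $f$
converge locally uniformly. The set $\{A\in\Gamma:P(A)\geq m\}$ is convex, and so
by \cite{hl2} one has the following standard fact.
\begin{proposition}\label{mollify}
Let $u$ be a solution of $P(D^2u)=f$ with $f\geq m>0$. Let $v$ be the convolution
of $u$ with a smooth compactly supported probability density. Then $D^2v\in\Gamma$
and $P(D^2v)\geq m$ wherever $v$ is defined. In particular $u$ is subharmonic.
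\end{proposition}

In the quaternionic case we will use the {\itshape minimum principle}
(\cite{alesker1}, Theorem 2.2.1). Let $\Omega$ be a bounded open set, and let
$u,v\in C(\bar\Omega)$ be psh in $\Omega$ with $\det\pt u\leq\det\pt v$. Then the
minimum of $u-v$ is attained on $\partial\Omega$. The next proposition is known
\cite{wan-wang}.
\begin{proposition}
A continuous psh function $u$ with $\det\pt u=4^nf$ in the sense of
\cite{alesker1} is a solution of $P(D^2u)=f$ for $P$ from Example \ref{ex}(1).
\end{proposition}
{\bf Proof.} Let $u-\varphi$ have a local maximum at $x$. Restricting to
quaternionic lines we get $\pt\varphi(x)\geq0$. Assume that
$\det\pt\varphi(x)<4^nf(x)$. For small $\eps>0$ the function
$\varphi+\eps|q-x|^2$ is psh near $x$ and satisfies the same inequality there. But
$\varphi+\eps|q-x|^2-u$ has a strict local minimum at $x$, contrary to the minimum
principle. Condition (b) is checked in the same way with $\varphi-\eps|q-x|^2$.
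\qed

We will need two theorems on uniformly elliptic equations. For the first one see
\cite{cc}, Theorem 6.6; the solutions in it are viscosity solutions by
\cite{lions}.
\begin{theorem}[Evans, Krylov]\label{ek}
Let $F$ be concave and uniformly elliptic on $\cs$, $F(0)=0$. Let
$u\in W^{2,p}_{loc}(\RR^d)$, $p>d$, satisfy $F(D^2u)=1$ almost everywhere. Then
there are $\alpha,C>0$ such that for all $R$
$$[D^2u]_{C^\alpha(B_R)}\leq CR^{-2-\alpha}\big(\sup_{B_{2R}}|u|+R^2\big).$$
\end{theorem}
\begin{theorem}[Savin \cite{savin}]\label{savin}
Let $F(N,x)$ be continuous on $\cs\times B_1$, non-decreasing in $N$, and
$F(0,x)=0$. Assume that for $|N|\leq1$ it is uniformly elliptic and has finite
$C^2$-norm. Let $0<\alpha<1$. There is $\eta>0$, depending only on $d$, $\alpha$,
the ellipticity constants and this norm, such that every viscosity solution of
$F(D^2v,x)=0$ with $|v|\leq\eta$ in $B_1$ satisfies
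$\|v\|_{C^{2,\alpha}(B_{1/2})}\leq1$.
\end{theorem}

\subsection{A singular mean value.}
Let $s_d$ be the area of the unit sphere in $\RR^d$. For $h>0$ put
$$\chi_h(y)=\frac2{s_dh^2}\,|y|^{2-d}\ \mbox{ for }|y|<h,\qquad
\chi_h(y)=0\ \mbox{ for }|y|\geq h.$$
This is a probability density. We write $u_h=u*\chi_h$.
\begin{lemma}\label{mean}
For a smooth subharmonic function $u$ one has
$0\leq u_h-u\leq h^2\Delta u_h$.
\end{lemma}
{\bf Proof.} Let $M_r(x)$ be the mean value of $u$ over the sphere of radius
$r\leq h$ centered at $x$. By Green's formula
$$M_r(x)-u(x)=\frac1{(d-2)s_d}\int_{B_r}\big(|y|^{2-d}-r^{2-d}\big)\Delta u(x+y)\,dy.$$
The right hand side lies between $0$ and
$\frac{h^2}{2(d-2)}(\Delta u*\chi_h)(x)$. It remains to observe that $u_h(x)$ is
an average of the numbers $M_r(x)$. \qed

The next lemma is the heart of the proof.
\begin{lemma}\label{key}
Let $a,K,C_0,\kappa,m$ be as in Lemma \ref{trace}. Let $\cb$ be a closed ball. Let
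$u$ be a solution of $P(D^2u)=f$, $m\leq f\leq(1+\kappa)m$, in an open set
containing all points at distance at most $h$ from $\cb$. Let $\omega$ be a
quadratic polynomial with $D^2\omega-\kappa aI\in\Gamma$, and let
$$\Psi=u_h-(1+\kappa)u+\omega.$$
If $\max_\cb\Psi>\max_{\partial\cb}\Psi$, then $\max_\cb\Psi$ is attained at a
point $y$ such that
$$u_h(y)-u(y)\leq C_0h^2.$$
\end{lemma}
{\bf Proof.} Let $u^\tau$, $\tau\to0$, be the standard mollifications of $u$, and
let $v=(u^\tau)_h$. The functions $v-(1+\kappa)u+\omega$ converge to $\Psi$
uniformly on $\cb$. So for small $\tau$ they attain their maxima at interior
points $y_\tau$. Put $A=D^2v(y_\tau)$. By Proposition \ref{mollify} we have
$A\in\Gamma$ and $P(A)\geq m$.

Apply Definition \ref{solution}(b) to $\varphi=(v+\omega)/(1+\kappa)$ at $y_\tau$.
Together with (\ref{concave}) it gives
$$P(A+\kappa aI)\leq P(A+D^2\omega)\leq(1+\kappa)^kf(y_\tau)\leq(1+\kappa)^{k+1}m.$$
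By Lemma \ref{trace} we get $\Delta v(y_\tau)\leq C_0$. By Lemma \ref{mean} applied
to $u^\tau$ we get $v(y_\tau)-u^\tau(y_\tau)\leq C_0h^2$. Any limit point $y$ of
$\{y_\tau\}$ is as required. \qed

\subsection{A compactness theorem.}
In this and the next subsection we fix a strictly admissible quadratic form $Q$.
We choose $a>0$ so small that the form $Q_1=Q-a|x|^2$ satisfies
$D^2Q_1-2aI\in\Gamma$.
\begin{proposition}\label{compact}
Let $u_j$ be solutions of $P(D^2u_j)=f_j$ in balls $B_{R_j}$, where
$R_j\to\infty$ and $f_j\to1$ locally uniformly. Assume that for some $b$ and all
$j$
$$Q-1\leq u_j\leq b(1+|x|^2).$$
Then a subsequence of $\{u_j\}$ converges locally uniformly to a quadratic
polynomial which solves $P(D^2u)=1$.
\end{proposition}
{\bf Proof.} Put $\phi_j=u_j-Q_1+2$. Then $\phi_j\geq a|x|^2+1$, and there are
$c_1,c_2>0$ such that
$$c_1(1+|x|)^2\leq\phi_j\leq c_2(1+|x|)^2.$$
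Fix $0<h\leq1$ and put $W_j=(u_j)_h-u_j$. There is $K$, independent of $j$ and
$h$, such that $0\leq W_j\leq K\phi_j$ in $B_{R_j-1}$. Let $C_0=C_0(a,K)$.

\medskip
{\bf Claim.} {\itshape For every $R$ one has
$\limsup_j\max_{\bar B_R}W_j\leq C_0h^2$.}
\medskip

Assume that this is false. Then the number
$$\kappa=\sup_R\ \limsup_{j\to\infty}\ \max_{\bar B_R}\frac{W_j-C_0h^2}{\phi_j}$$
satisfies $0<\kappa\leq K$. Choose $\eta>0$ such that
\begin{equation}\label{eta}
36c_2\eta<\kappa a,\qquad 9c_2\eta<\kappa c_1.
\end{equation}
By the definition of $\kappa$ there exist $R$, an arbitrarily large $j$, and a
point $z\in\bar B_R$ such that
$$W_j(z)-C_0h^2\geq(\kappa-\eta)\phi_j(z),\qquad
W_j-C_0h^2\leq(\kappa+\eta)\phi_j\ \mbox{ on }\bar B_{2R+1}.$$
We take $j$ so large that $m\leq f_j\leq(1+\kappa)m$ on $B_{2R+3}$ for some
$m\leq2$.

Let $\cb$ be the closed ball with center $z$ and radius $\rho=(1+|z|)/2$. It lies
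in $\bar B_{2R+1}$. On $\cb$ we have $\rho\leq1+|x|\leq3\rho$, and therefore
$c_1\rho^2\leq\phi_j\leq9c_2\rho^2$. Consider
$$\Psi=W_j-C_0h^2-\kappa\phi_j-\frac{\kappa a}2|x-z|^2.$$
This function has the form required in Lemma \ref{key}, with
$D^2\omega=\kappa(D^2Q_1-aI)$. We have
$$\Psi(z)\geq-9c_2\eta\rho^2,\qquad
\Psi\leq\Big(9c_2\eta-\frac{\kappa a}2\Big)\rho^2\ \mbox{ on }\partial\cb.$$
By the first inequality in (\ref{eta}) the lemma applies. Thus $\Psi$ attains its
maximum at a point $y$ with $W_j(y)\leq C_0h^2$. But then
$$-9c_2\eta\rho^2\leq\Psi(z)\leq\Psi(y)\leq-\kappa\phi_j(y)\leq-\kappa c_1\rho^2.$$
This contradicts the second inequality in (\ref{eta}). The claim is proved.

The functions $u_j$ are locally uniformly bounded and $\chi_h\in L^1$. So for
fixed $h$ the functions $(u_j)_h$ are locally equicontinuous. Choose a subsequence
along which they converge locally uniformly for each $h=1,\frac12,\frac13,\dots$.
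By the claim the $u_j$ themselves converge locally uniformly along this
subsequence. The limit $u$ solves $P(D^2u)=1$ in $\RR^d$, and
$0\leq u_h-u\leq C_0h^2$ for all $h\leq1$. Since
$h^{-2}(u_h-u)\to\frac1{4d}\Delta u$ in the sense of distributions, we get
$$0\leq\Delta u\leq T:=4dC_0.$$
Hence $u\in W^{2,p}_{loc}$ for all finite $p$, and $u$ is twice differentiable
almost everywhere. At almost every point $D^2u$ belongs to the set
${\cal K}=\{A\in\Gamma:P(A)=1,\ \tr A\leq T\}$.

Put $F(N)=\inf_{A\in{\cal K}}dg_A(N)$. This function is concave. It is uniformly
elliptic by Lemma \ref{elliptic}, and it equals 1 on ${\cal K}$ by
(\ref{concave}). So Theorem \ref{ek} applies to $u$. Since
$|u|\leq C(1+|x|^2)$, it gives $[D^2u]_{C^\alpha(B_R)}\leq CR^{-\alpha}$ for
$R\geq1$. Letting $R\to\infty$ we see that $D^2u$ is constant. \qed

\subsection{The interior estimate.}
First let us show that a quadratic bound from below at a point implies a quadratic
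bound from above.
\begin{lemma}\label{upper}
Let $u$ be a solution of $P(D^2u)=f$ in $B_1$ with $\frac12\leq f\leq2$. Assume
that $Q-\delta\leq u\leq M$ and $u(0)\leq\delta$, where $0<\delta\leq1$ and $M>0$.
Then
$$u\leq b(|x|^2+\delta)\quad\mbox{in }B_{1/8},$$
where $b$ depends only on $Q$ and $M$.
\end{lemma}
{\bf Proof.} Choose $L$ with $|Q|\leq L|x|^2$. Put
$\phi=u-Q_1+\delta\geq a|x|^2$ and $\kappa=K=3+4(M+L+1)/a$. For $0<h<\frac14$
consider $\Psi=u_h-u-\kappa\phi$ on $\bar B_{1/2}$. On the boundary
$u_h-u\leq M+L+1$ and $\phi\geq a/4$, so $\Psi\leq0$ there. Either $\Psi\leq0$
everywhere, or Lemma \ref{key} applies with $m=\frac12$. Since $\phi\geq0$, in
both cases $\Psi\leq C_0h^2$. At the origin this gives
$$u_h(0)\leq(1+2\kappa)\delta+C_0h^2.$$
The function $u+\delta+Lh^2$ is subharmonic and non-negative in $B_h$, and
$\chi_h\geq2s_d^{-1}h^{-d}$ there. Let $|x|=h/2$. The mean value inequality over
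the ball of radius $h/2$ centered at $x$ yields
$u(x)\leq C(u_h(0)+\delta+Lh^2)$, where $C$ depends only on $d$. The lemma
follows. \qed

\begin{theorem}\label{estimate}
For every strictly admissible quadratic form $Q$ and every $M>0$ there exist
$\delta,\rho,C>0$ with the following property. Let $f\in C^\infty(B_1)$,
$f(0)=1$, $\frac12\leq f\leq2$, $\|f\|_{C^3}\leq M$. Let $u$ be a solution of
$P(D^2u)=f$ in $B_1$ such that
$$Q-\delta\leq u\leq M,\qquad u(0)\leq\delta.$$
Then $u\in C^\infty(B_\rho)$, and $|D^2u|+|D^3u|\leq C$ in $B_\rho$.
\end{theorem}
{\bf Proof.} Assume the contrary. Then for each $j$ there is a solution $u_j$
which violates the statement with $\delta=j^{-2}$, $\rho=1/(4j)$, $C=j^2$. Put
$U_j(x)=j^2u_j(x/j)$. These functions solve equations $P(D^2U_j)=f_j$, where
$f_j\to1$ in $C^3$ on compact sets. By Lemma \ref{upper}
$$Q-1\leq U_j\leq b(1+|x|^2)\quad\mbox{in }B_{j/8}.$$
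By Proposition \ref{compact} we may assume that $U_j$ converges locally uniformly
to a quadratic polynomial $U$ with $D^2U\in\Gamma^\circ$ and $P(D^2U)=1$.

By Lemma \ref{elliptic} the linearization of the equation at $U$ is an elliptic
operator with constant coefficients. By the implicit function theorem, for large
$j$ there are $w_j$ with $P(D^2w_j)=f_j$ in $B_1$ and $w_j\to U$ in
$C^{4,1/2}(\bar B_1)$.

For $A\in\cs$ and $s>0$ let $G(A,s)$ be the unique real $t$ such that
$A-tI\in\Gamma$ and $P(A-tI)=s$. The function $G$ is smooth, and
$$d_AG(N)=dg_{A-tI}(N)/dg_{A-tI}(I).$$
By Lemma \ref{elliptic} it is uniformly elliptic on compact sets. Definition
\ref{solution} says precisely that $u$ is a viscosity solution of $G(D^2u,f)=0$.
Hence $U_j-w_j$ is a viscosity solution of the equation defined by
$$F_j(N,x)=G(N+D^2w_j(x),f_j(x)).$$
The $F_j$ satisfy the assumptions of Theorem \ref{savin} uniformly in $j$, and
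$U_j-w_j\to0$ uniformly in $B_1$. So for large $j$ the functions $U_j$ are bounded
in $C^{2,\alpha}(B_{1/2})$. By the Schauder theory they are smooth in $B_{1/2}$
and bounded in $C^3(B_{1/4})$. Thus $|D^2u_j|+|D^3u_j|\leq C'j$ in $B_{1/(4j)}$
with $C'$ independent of $j$. For large $j$ this is a contradiction. \qed

\begin{corollary}\label{criterion}
Let $u$ be a solution of $P(D^2u)=f$ with smooth positive $f$. Then $u$ is smooth
near a point $x_0$ if and only if there is a strictly admissible function
$\varphi$ near $x_0$ such that $u-\varphi$ has a local minimum at $x_0$.
\end{corollary}
{\bf Proof.} If $u$ is smooth take $\varphi=u$. Conversely, we may assume that
$x_0=0$ and $f(0)=1$. After subtracting an affine function we have $u(0)=0$ and
$u\geq Q$ near $0$, where $D^2Q=D^2\varphi(0)-\eps I\in\Gamma^\circ$. Apply Theorem
\ref{estimate} to $r^{-2}u(rx)$ with a small fixed $r$. \qed

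\subsection{The Liouville theorem.}
\begin{theorem}\label{liouville}
Let $u$ be a solution of $P(D^2u)=1$ in $\RR^d$. Then $u$ is a quadratic
polynomial if and only if the following two conditions hold:

(i) $u-Q$ is bounded from below for some strictly admissible quadratic form $Q$;

(ii) $\liminf_{R\to\infty}R^{-2}\sup_{B_R}u<\infty$.
\end{theorem}
{\bf Proof.} For a quadratic solution take $Q$ with $D^2Q=D^2u-\eps I$.
Conversely, (i) and (ii) show that there are $M$ and arbitrarily large $R$ for
which $R^{-2}u(Rx)$ satisfies the assumptions of Theorem \ref{estimate}. Hence $u$
is smooth and $|D^3u|\leq C/R$ in $B_{\rho R}$. Let $R\to\infty$. \qed

Let us give an application to the quaternionic equation with critical exponent.
For $m=1$ it is the Yamabe equation $-\Delta w=w^3$ for $w=-\phi$, and the result
is Obata's theorem \cite{obata} on $S^4$.
\begin{corollary}\label{obata}
Let $\phi\in C^2(\HH^m)$ be a negative psh function with
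$$\det\pt\phi=(-\phi)^{2m+1}.$$
Assume that $(1+|x|^2)\phi(x)$ extends to a continuous negative function on
$\HH P^m$. Then $-1/\phi=c+(x-x_0)^*A(x-x_0)$, where $c>0$, $x_0\in\HH^m$, and $A$
is a positive definite hyperhermitian matrix.
\end{corollary}
{\bf Proof.} Put $U=-1/\phi$ and $u(q_0,q')=|q_0|^2U(q'q_0^{-1})$ for $q_0\ne0$.
By assumption $u$ extends continuously to $\HH^{m+1}$ and lies between two
positive multiples of $|q|^2$.

Let us compute $\det\pt u$ at a point with $q_0\ne0$. Using right multiplication
by a quaternion and a linear map $q'\mapsto q'-x_1q_0$, which translates $U$, we
may assume that the point is $(1,0)$. Let $p=\nabla U(0)\in\HH^m$. Up to terms of
higher order
$$u=U(0)|q_0|^2+\Re(\bar q_0p^*q')+\tfrac12D^2U(0)(q',q').$$
Therefore at this point
$$\pt u=\begin{bmatrix}8U&4p^*\\4p&\pt U\end{bmatrix}.$$
The Schur complement of the entry $8U$ is $\pt U-2pp^*/U=U^2\pt\phi$. So $\pt u>0$
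and $\det\pt u=8U^{2m+1}\det\pt\phi=8$.

The hyperplane $E=\{q_0=0\}$ is removable. Indeed $\pt|q_0|^{-2}=0$ outside $E$.
Let $u-\varphi$ have a strict local maximum at $z\in E$. Then
$u-\varphi-\eps|q_0|^{-2}$ has local maxima at points $z_\eps\notin E$ tending to
$z$, and $\pt\varphi\geq\pt u$ at these points. In the limit we get Definition
\ref{solution}(a). For (b) use $u-\varphi+\eps|q_0|^{-2}$.

By Theorem \ref{liouville} the function $u$ is a positive definite quadratic form.
It is invariant under right multiplication by unit quaternions, so it is
hyperhermitian. It remains to put $q_0=1$ and to complete the square. \qed

\section{Singular solutions in convex domains.}
In this section $q=(x,y)\in\HH^{n-1}\times\HH$, $n\geq2$, and solutions are
understood in the sense of \cite{alesker1}. We put
$$\nu=2-\frac2n,\qquad\Omega=\{|x|^\gamma+|y|^2<1\},\quad\mbox{where }0<\gamma<\nu.$$

\subsection{The Dirichlet problem.}
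For a function $\theta(r)$ of $r=|x|$ one has, in the variables $x$,
\begin{equation}\label{radial}
\pt\theta=\frac{4\theta'}r\,Id+\Big(\theta''-\frac{\theta'}r\Big)\frac{xx^*}{r^2}.
\end{equation}
For $0\leq\eps<1$ put
$$\varrho_\eps=(|x|^2+\eps^2)^{\gamma/2}+|y|^2-1,\qquad\Omega_\eps=\{\varrho_\eps<0\}.$$
If $\eps>0$ then $\pt\varrho_\eps\geq\gamma\,Id$ on $\bar\Omega_\eps$ by
(\ref{radial}). So $\Omega_\eps$ is a smooth strictly pseudoconvex domain. By
\cite{alesker2} there is a psh function $u_\eps\in C(\bar\Omega_\eps)$ with
$\det\pt u_\eps=1$ which vanishes on the boundary. By \cite{zhu} it belongs to
$C^\infty(\bar\Omega_\eps)$. We extend it by zero.

\begin{proposition}\label{exist}
As $\eps\to0$ the functions $u_\eps$ converge uniformly. The limit $u$ is the
unique function in $C(\bar\Omega)$ which is psh in $\Omega$ and satisfies
$\det\pt u=1$, $u|_{\partial\Omega}=0$. The functions $u_\eps$ and $u$ satisfy a
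uniform H\"older condition with exponent $\beta=\min\{\gamma,1\}$.
\end{proposition}
{\bf Proof.} By the minimum principle $\varrho_\eps/\gamma\leq u_\eps\leq0$ in
$\Omega_\eps$. If $\eps'<\eps$ then
$0\leq\varrho_\eps-\varrho_{\eps'}\leq\eps^\gamma$. Hence
$|u_\eps-u_{\eps'}|\leq\eps^\gamma/\gamma$ outside $\Omega_\eps$, and by the
minimum principle also inside. So the uniform limit $u$ exists. It solves the
equation by the weak continuity of the Monge-Amp\`ere measure (\cite{alesker1},
Theorem 2.1.11), and it is unique by the minimum principle.

The functions $\min\{\varrho_\eps,0\}$ are uniformly $\beta$-H\"older. Therefore
$|u_\eps(q+e)-u_\eps(q)|\leq C|e|^\beta$ for all $q$ outside
$\Omega_\eps\cap(\Omega_\eps-e)$. By the minimum principle this holds inside as
well. \qed

\subsection{The singularity.}
The following barrier has no real or complex counterpart.
\begin{lemma}\label{barrier}
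Let $w$ be a harmonic function on an open subset of $\HH$, and let $\alpha>0$.
Then the function $b(x,y)=|x|^{2\alpha}\,w(y)_+^{1+\alpha}$ is psh.
\end{lemma}
{\bf Proof.} The function $b$ is continuous and non-negative. So it suffices to
touch it from below by a psh function at each point where $b>0$. For $x\ne0$ and
$s>0$ Young's inequality gives
$$b(x,y)\geq(1+\alpha)s^\alpha w(y)-\alpha s^{1+\alpha}|x|^{-2},$$
with equality if $s=w(y)|x|^2$. The right hand side is psh, since $\pt w=0$ and
since $\pt(-|x|^{-2})=8|x|^{-4}(Id-xx^*/|x|^2)\geq0$ by (\ref{radial}). \qed

\begin{theorem}\label{singular}
Let $u$ be the solution from Proposition \ref{exist}. There exist $c_0>0$ and
$r_0<1$ such that
$$u(x,y)\geq u(0,y)+c_0|x|^\gamma\quad\mbox{whenever }(x,y)\in\Omega,\ |y|>r_0.$$
In particular $u$ is not twice differentiable at any point $(0,y)$ with
$r_0<|y|<1$.
\end{theorem}
{\bf Proof.} (1) By uniqueness $u$ is invariant under $Sp(n-1)\times Sp(1)$. So it
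depends only on $|x|$ and $|y|$. Being subharmonic in $x$, it is non-decreasing in
$|x|$. Also $u<0$ in $\Omega$ by the strong maximum principle.

Put $\sigma=|y|^{-2}-1$; this function is harmonic for $y\ne0$. Since $u(0,y)$ is
radial and subharmonic in the unit ball of $\RR^4$, we can write
$u(0,y)=\Phi(\sigma)$, where $\Phi$ is convex and non-increasing on $[0,\infty)$,
and $\Phi(0)=0$. Let $c=-\Phi(1)/2>0$, and choose $\sigma_1\in(0,1)$ with
$\Phi(\sigma_1)\geq-c$.

Fix $\sigma_*\in(0,\sigma_1]$. Let $\ell\leq\Phi$ be an affine function of
$\sigma$ with $\ell(\sigma_*)=\Phi(\sigma_*)$. Its slope is at most $-c$, and
$\ell(0)\leq0$. So $\ell(\sigma)\leq-c\sigma$. For $y\ne0$ put
$$U=u-\ell(\sigma).$$
Then $U$ is psh and $\det\pt U=1$. Since $\sigma\geq1-|y|^2$, we have
\begin{equation}\label{start}
U\geq0\ \mbox{ everywhere},\qquad U\geq c|x|^\gamma\ \mbox{ on }\partial\Omega.
\end{equation}

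(2) Put $p=1+\gamma/2$ and $R_j=2^{-j}R_0$, where $R_0<1$ is to be chosen. Define
$\tau_0=R_0^\gamma$ and $\tau_{j+1}=\tau_j-\delta_j$, where $\delta_j>0$ is
determined by
\begin{equation}\label{delta}
c\,R_{j+1}^\gamma(\delta_j/\tau_0)^p=R_j^\nu/4.
\end{equation}
Thus $\delta_j/\tau_0=(2^{\gamma-2}c^{-1}R_j^{\nu-\gamma})^{1/p}$. Since
$\gamma<\nu$, we can choose $R_0$, depending only on $c,\gamma,n$, so small that
$\sum\delta_j\leq\tau_0/2$. Then $\tau_j\geq\tau_0/2$ for all $j$. Put
$$b_j=c\,|x|^\gamma\Big(\frac{(\tau_j-\sigma)_+}{\tau_0}\Big)^p.$$
By Lemma \ref{barrier} these functions are psh for $y\ne0$. By (\ref{start}) we
have $U\geq b_j$ on $\partial\Omega$, and also wherever $\sigma\geq\tau_j$.

\medskip
{\bf Claim.} {\itshape $U\geq b_j$ at all points of $\Omega$ with $|x|=R_j$,
$y\ne0$.}
\medskip

We use induction in $j$. If $|x|=R_0$ then
$\sigma\geq1-|y|^2>R_0^\gamma=\tau_0$. So the claim holds for $j=0$. Assume it for
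some $j$, and consider the open set
$$\Omega^j=\Omega\cap\{|x|<R_j,\ |y|^2>\tfrac12\}.$$
Its boundary is contained in $\partial\Omega\cup\{\sigma=1\}\cup\{|x|=R_j\}$.
Hence $U\geq b_j$ on $\partial\Omega^j$. The polynomial
$$\psi=\tfrac18R_j^\nu\big(R_j^{-2}|x|^2+|y|^2-2\big)$$
satisfies $\det\pt\psi=R_j^{n\nu-2(n-1)}=1$, and $-R_j^\nu/4\leq\psi\leq0$ on
$\Omega^j$. By (\ref{concave}) and approximation, $\det\pt(b_j+\psi)\geq1$. So the
minimum principle gives
$$U\geq b_j+\psi\geq b_j-R_j^\nu/4\quad\mbox{in }\Omega^j.$$
Now take a point of $\Omega$ with $|x|=R_{j+1}$. If $\sigma\geq\tau_{j+1}$ there is
nothing to prove. Otherwise the point lies in $\Omega^j$, and
$$(\tau_j-\sigma)^p\geq(\tau_{j+1}-\sigma)^p+\delta_j^p.$$
By (\ref{delta}) this means that $b_j-R_j^\nu/4\geq b_{j+1}$. The claim is proved.

(3) Let $(x,y)\in\Omega$ with $x\ne0$ and
$\sigma(y)\leq\min\{\sigma_1,\tau_0/4\}$. Apply the above with
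$\sigma_*=\sigma(y)$. Since $|x|^\gamma<\sigma_*<R_0^\gamma$, there is $j$ with
$R_j\leq|x|<2R_j$. The function $U$ is non-decreasing in $|x|$, so the claim gives
$$u(x,y)-u(0,y)=U(x,y)\geq c\,4^{-p}R_j^\gamma\geq c\,4^{-p}2^{-\gamma}|x|^\gamma.$$
This is the required inequality. The last statement follows because $u$ is even in
$x$ and $\gamma<2$. \qed

\begin{corollary}\label{noestimate}
Let $n\geq3$ and $1<\gamma<\nu$. The domains $\Omega_\eps$, $0<\eps\leq\frac12$,
are smooth, lie in a fixed ball, and their principal curvatures have a common
positive lower bound. The solutions $u_\eps$ are smooth up to the boundary, vanish
on it, and are bounded in $C^1(\bar\Omega_\eps)$. Nevertheless there are a ball
$\cb$ and $c>0$ such that $u_\eps\leq-c$ on $\cb$ for small $\eps$, and
$\sup_\cb\Delta u_\eps\to\infty$ as $\eps\to0$.
\end{corollary}
{\bf Proof.} On $\bar\Omega_\eps$ we have
$D^2\varrho_\eps\geq\gamma(\gamma-1)I$, and $|\nabla\varrho_\eps|$ is bounded. This
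gives the bound on the curvatures. The $C^1$-bound is contained in Proposition
\ref{exist}. Let $\cb\subset\Omega$ be a small closed ball centered at a point
$(0,y)$ with $|y|>r_0$. If $\Delta u_\eps$ were bounded on $\cb$ along a sequence,
then $\Delta u$ would be bounded there. Then $u$ would be of class $C^{1,\alpha}$
inside $\cb$ for all $\alpha<1$, contrary to Theorem \ref{singular}. \qed

\section*{Appendix.}
Here we show that condition (i) of Theorem \ref{liouville} cannot be omitted for
the quaternionic equation. The construction imitates the Gibbons--Hawking
description of the Taub--NUT metric, with $\RR^5$ in place of $\RR^3$. It suffices
to consider $n=2$, since for larger $n$ one can add
$\frac18(|q_3|^2+\dots+|q_n|^2)$.

\medskip
{\bf Proposition.} {\itshape There is a smooth psh function $u$ on $\HH^2$ with
$\det\pt u=1$ and $|u|\leq C(1+|q|^2)$ which is not a polynomial.}
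\medskip

{\bf Proof.} On the complement of the ray $\{x=0,\ t\geq0\}$ in $\HH\times\RR$
consider
$$H(x,t)=\frac{|x|^2}8-\frac{t^2}2-\frac1{\sqrt{|x|^2+t^2}-t}.$$
A direct computation shows that $H$ is harmonic and
$H_{tt}=-1-(|x|^2+t^2)^{-3/2}<0$. For each $x$ the derivative $H_t(x,\cdot)$ takes
all real values. Put $s=\Re y$ and
$$u(x,y)=\max_t\{st+H(x,t)\}.$$
The maximum is attained at a unique non-degenerate critical point, so $u$ is
smooth. At this point
$$u_{ss}=-\frac1{H_{tt}},\qquad\nabla_xu_s=-\frac{\nabla_xH_t}{H_{tt}},\qquad
\Delta_xu=\Delta_xH-\frac{|\nabla_xH_t|^2}{H_{tt}}.$$
Hence $u_{ss}>0$ and
$$\det\pt u=u_{ss}\Delta_xu-|\nabla_xu_s|^2=-\Delta_xH/H_{tt}=1.$$
In particular $u$ is psh. Clearly $u\leq|x|^2/8+s^2/2$, and the choice $t=-1$
gives $u\geq-s-1$. Finally $u(0,y)\sim-\sqrt{2s}$ as $s\to+\infty$, so $u$ is not
a polynomial. \qed

\end{document}
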